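# Maximum Coverage on Streams with Deletions: Greedy Is Exactly Optimal

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider Max Coverage and Max Unique Coverage on streams in which sets are both inserted and deleted. There are $n$ elements and $m$ sets, and at most $k$ surviving sets must be selected. For Max Coverage, the greedy algorithm selects one set per pass and reaches the ratio $1-(1-1/k)^p$ after $p\le k$ passes.

Our first main result is that this ratio is exactly optimal. For every fixed $k$ and $p$, exceeding it by a constant requires $m^{\Omega(1)}$ space. A constant ratio therefore takes $\Omega(k)$ passes in small space. The previous bound, by Assadi and Khanna, was $\Omega(\log k/\log\log k)$, and one pass suffices without deletions. For Max Unique Coverage, the optimal ratio is $\Theta(\min\{p/k,1/\log k\})$. Our second main result is that no constant-pass semi-streaming algorithm achieves the ratio $k^{-1+\varepsilon}$, even when $m$ is polynomial in $n$. This answers a question of Assadi and Khanna. We also show that, for large $k$ and $N$ distinct sets, the space needed for a constant ratio for Max Coverage in $p$ passes grows as $N^{\Theta(1/p)}$. The lower bounds apply to arbitrary randomized algorithms on streams of length polynomial in $m$.

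## 1 Introduction

In **Max Coverage**, the input is a collection of $m$ subsets of an $n$-element universe, and the task is to select at most $k$ of them with the largest union. In **Max Unique Coverage**, an element counts only if exactly one selected set contains it.

**Streaming.** Both problems are well understood when sets are only inserted. For Max Coverage, McGregor and Vu [17] use $\tilde O_\varepsilon(k)$ space to obtain the ratio $1/2-\varepsilon$ in one pass and $1-1/e-\varepsilon$ in constantly many passes. They also show that exceeding $1-(1-1/k)^k$ in constantly many passes takes $\Omega(m/k^2)$ space. McGregor, Tench and Vu [16] began the streaming study of Max Unique Coverage. Cervenjak, Gan, Umboh and Wirth [4] then showed that its optimal ratio in small space is $\Theta(1/\log k)$. For both problems, one pass is within a constant factor of any constant number of passes.

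**Deletions.** In a *dynamic* stream, sets may also be deleted, and the instance consists of those that survive. For Max Coverage, Assadi and Khanna [3] obtained the ratio $1-1/e-\varepsilon$ in $O(\log m)$ passes. Chakrabarti, McGregor and Wirth [5] reduced the space to $\tilde O_\varepsilon(k)$. Assadi and Khanna also proved that a $p$-pass algorithm either uses $k\,m^{\Omega(1/p)}$ space or has ratio $k^{-\Omega(1/p)}$.

This leaves a wide gap, since greedy guarantees only about $p/k$ after $p$ passes. Assadi and Khanna asked whether any nontrivial ratio is possible in constantly many passes and semi-streaming space, meaning $\tilde O(n)$ bits. They also asked whether their lower bound can be matched. That bound comes from a distributed model in which they achieve the ratio $\Omega(k^{-1/(p+1)}/p)$, so a substantially stronger bound needs a different approach.

### 1.1 Our Contributions

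**Main Result 1: The Exact Threshold.** Fix $k$ and $p$. We prove that the approximation threshold of Max Coverage, for $p$ passes over a dynamic stream and $m^{o(1)}$ space, is exactly
$$1-(1-1/k)^{\min\{p,k\}}.$$
Greedy attains it (Theorem 3.1). The matching lower bound is Theorem 4.1 for $p\le k$, and follows from [17] for $p>k$. In particular, allowing $g(k)\operatorname{polylog}(mn)$ space does not help, for any function $g$.

**Implication for Max Unique Coverage.** All our lower bounds also hold for Max Unique Coverage. We give an algorithm with ratio $\Omega(\min\{p/k,1/\log k\})$. Theorem 4.1 and the lower bound of [4] show that this order is optimal.

**Main Result 2: Semi-Streaming.** For constant $p$ and $\varepsilon$, the ratio $k^{-1+\varepsilon}$ requires $m^{\Omega(1)}/k$ space, with an exponent independent of $k$ (Theorem 4.2). This rules out any fixed polynomial in $n$ as a space bound, on instances with $m=\operatorname{poly}(n)$. Selecting the largest set already gives the ratio $1/k$, so both questions of Assadi and Khanna have negative answers.

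**Space versus Passes.** Let $N$ be the number of distinct sets in the stream. Once $k$ is a large enough multiple of $p^4$, a constant ratio for Max Coverage takes $N^{\Theta(1/p)}$ space, up to factors polynomial in $k\log(mn)$ (Theorems 3.1 and 4.3).

For example, take $k=\log^5N$, polylogarithmic space, and $m$ quasipolynomial in $N$. Then $\Theta(\log N/\log\log N)$ passes are necessary and sufficient. In terms of $m$, the same theorem gives $\Omega(\sqrt{\log m/\log\log m})$ passes. The bound of [3] is below $\log\log m$ in this range.

| Reference | Ratio | Space lower bound for $p$ passes |
|---|---|---|
| [3] | $k^{-O(1/p)}$ | $k\,m^{\Omega(1/p)}$ |
| Theorem 4.1 | $1-(1-1/k)^p+\varepsilon$ | $m^{\Omega_{k,p,\varepsilon}(1)}$ |
| Theorem 4.2 | $k^{-1+\varepsilon}$ | $m^{\Omega_{p,\varepsilon}(1)}/k$ |
| Theorem 4.3 | any constant, if $k\ge Cp^4$ | $(N/k)^{\Omega(1/p)}/p$ |

*Table 1. Lower bounds for Max Coverage on dynamic streams.*

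### 1.2 Technical Overview

**From Streams to Sketches.** We first replace a $p$-pass algorithm by $p$ adaptive rounds of linear measurements. Reductions of this kind are due to Li, Nguyen and Woodruff [14] and, for several passes, Ai et al. [1]. Both need extremely long streams. Hosseini, Lovett and Yaroslavtsev [8] handle polynomial-length streams with modular updates, and Jiang, Liu and Yu [9] handle polynomial-length integer streams. Following [8], we split the input into many random summands. We then prove the multi-pass statement we need by an entropy argument and a Ruzsa-type covering argument.

**Layers of Decoys.** The hard instance has $p$ layers of decoy sets, each of small coverage. It may also contain target sets of large coverage. We show that the sketch of the targets and of all layers after the $j$th is a short integer combination of sketches of sets in layer $j$. Random copies of the sets in layer $j$ mask this combination, so each pass exposes only one more layer.

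One step of this argument repeatedly halves a distance. A related recurrence appears in the one-pass lower bound for Euclidean diameter by Giliberti and Hajiaghayi [7]. See also [12, 18] for lower bounds on diameter.

**Round Elimination.** We place an inner instance in a random block among independent decoy blocks, as in [2, 3].

### 1.3 Paper Structure

Section 2 fixes the model, and Section 3 gives the algorithms. Section 4 derives all three lower bounds from one theorem about hidden strings. Sections 5–7 prove that theorem, and Section 8 concludes.

## 2 Preliminaries

**Notation.** We write $\log$ for the binary logarithm, $H_k$ for the $k$th harmonic number, $\mathsf H$ for entropy and $\Delta$ for total variation distance. For a random integer vector $Z$, put
$$\|v\|_Z=\Delta(Z,Z+v).$$
Then $\|-v\|_Z=\|v\|_Z$ and $\|v+v'\|_Z\le\|v\|_Z+\|v'\|_Z$.

**Fact 2.1.** *Let $Z$ be a function of independent variables $Y_1,\dots,Y_T$. Then*
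$$\frac1T\sum_{i}\mathbb E_{y\sim Y_i}\,\Delta\big((Z\mid Y_i=y),Z\big)\le\sqrt{\mathsf H(Z)/T}.$$

This follows from $\sum_iI(Y_i;Z)\le\mathsf H(Z)$ and the inequalities of Pinsker and Jensen.

**Formal Problem Definition.** Each ID $i\in[m]$ names a set $S_i\subseteq[n]$, and different IDs may name equal sets. An update $(i,S_i,\pm1)$ changes the count of $i$. We use the strict turnstile convention: counts are never negative, but may exceed one during the stream. The final count vector $x$ lies in $\{0,1\}^m$, and $i$ is *live* if $x_i=1$. Streams have length at most $m^{c_0}$, for a sufficiently large absolute constant $c_0$.

An $s$-bit algorithm has $2^s$ memory states, and its output is determined by its final state and its random bits. It has *ratio* $\alpha$ if, with probability at least $2/3$, it outputs at most $k$ live IDs whose value is at least $\alpha$ times the optimum. The lower bounds allow unlimited time and free access to random bits. We write $\mathrm{OPT}$ for the optimum of Max Coverage, which is at least that of Max Unique Coverage.

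**Subsampling for the Data Stream Model.** Our algorithms use universe subsampling [16, 17]. Keep each element with probability $\rho$, using a $\operatorname{poly}(k/\varepsilon,\log mn)$-wise independent hash function. Let $L=Ck\varepsilon^{-2}\log(mn)$ for a large constant $C$. If $\rho\,\mathrm{OPT}\ge L/4$, then w.h.p. every collection of at most $k$ live sets has its rescaled coverage and unique coverage preserved to within $\varepsilon\,\mathrm{OPT}$.

We run all rates $\rho=2^{-i}$ in parallel. Each run counts the live sets with more than $L$ sampled elements and otherwise ignores them. We use the largest rate whose count is zero. If this rate is below one, some live set has more than $L$ elements at rate $2\rho$, so w.h.p. $\rho\,\mathrm{OPT}\ge L/4$. We may therefore assume that all sets have size at most $L$.

An $\ell_0$-sampler [10] then uses $\operatorname{poly}(L)$ bits to draw a uniform live set satisfying any predicate fixed before the pass. It can sample either from pairs $(i,S_i)$ or from distinct sets.

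## 3 Streaming Algorithms

**Theorem 3.1.** *The following ratios are achievable on dynamic streams.*

1. *For Max Coverage, $1-(1-1/k)^{\min\{p,k\}}-\varepsilon$, in $p$ passes and $\operatorname{poly}(k/\varepsilon,\log mn)$ space.*
2. *For Max Unique Coverage, $\min\{p/(16k),1/(2H_k)\}-\varepsilon$, with the same resources.*
3. *For Max Coverage with at most $N$ distinct sets, $1/2-\varepsilon$, in $p+1$ passes and $N^{1/p}\operatorname{poly}(k/\varepsilon,\log mn)$ space.*

Part 1 is the usual greedy algorithm, and part 3 is the sample-and-prune method of [13].

*Proof.* (1) In each pass, keep one sampler for every possible marginal gain, and select a set of largest gain. This produces the first $r=\min\{p,k\}$ greedy sets $G_1,\dots,G_r$, with gains $g_1\ge\dots\ge g_r$. Each step closes at least a $1/k$ fraction of the remaining gap to $\mathrm{OPT}$.

(2) Return the best subcollection of $G_1,\dots,G_r$. By [4, Section 4.1], some subcollection uniquely covers a $1/H_r$ fraction of their union. This suffices if the union has size at least $\mathrm{OPT}/2$.

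Otherwise $r=p$ and $g_p\ge\mathrm{OPT}/(2k)$. Choose $j$ to maximize $jg_j$, and put $i=\lfloor j/2\rfloor$. Then $g_{i+1}\le2g_j$. Outside $G_1\cup\dots\cup G_i$, the sets $G_{i+1},\dots,G_j$ each have at most $2g_j$ elements and together cover at least $(j-i)g_j$ elements. These elements therefore have average frequency at most two.

Keep each of $G_{i+1},\dots,G_j$ with probability $1/2$. An element of frequency $f$ is uniquely covered with probability $f2^{-f}\ge2^{-f}$. By convexity, the expected unique coverage is at least
$$\frac{(j-i)g_j}4\ge\frac{jg_j}8\ge\frac{p\,\mathrm{OPT}}{16k}.$$

(3) Try all values $v\le kL$ in parallel, and consider the run with $v=\mathrm{OPT}$. Call a live set *active* if its marginal gain is at least $v/(2k)$. In each pass, draw $O(kN^{1/p}\log m)$ independent samples from the distinct active sets. Scan the samples and add each one that is still active, stopping at $k$ sets.

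If we do not stop, no sample remains active. A union bound over all collections of at most $k$ sets shows that w.h.p. the number of distinct active sets has fallen by a factor of $2N^{1/p}$. After $p$ passes, either we hold $k$ sets or no set is active. In both cases the coverage is at least $v/2$. A final pass recovers the IDs. ∎

## 4 Space Lower Bounds

Each of the following theorems holds for both Max Coverage and Max Unique Coverage.

**Theorem 4.1.** *There is an absolute constant $c>0$ such that, for all $k\ge2$, $p\ge1$ and $\varepsilon\in(0,1)$, a $p$-pass algorithm with ratio $1-(1-1/k)^p+\varepsilon$ needs at least*
$$\frac{\varepsilon}{kp}\,m^{c\varepsilon^4/(p^3\log k)}$$
*bits, even when $n=k\lceil\log m\rceil$.*

**Theorem 4.2.** *For every $p\ge1$ and $\varepsilon\in(0,1)$, there is $c>0$ such that, for all sufficiently large $k$, a $p$-pass algorithm with ratio $k^{-1+\varepsilon}$ needs at least $m^c/k$ bits, even when $n=k^3\lceil\log m\rceil$.*

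**Theorem 4.3.** *For every $\alpha\in(0,1)$, there is $C$ with the following property. If $k\ge Cp^4$ and $s\ge2$, then no $p$-pass $s$-bit algorithm has ratio $\alpha$ on streams with at most $k(ps)^{Cp}$ distinct sets, $m=k(ps)^{Cp^2}$ and $n=k\lceil\log m\rceil$.*

### 4.1 High-Level Ideas of the Reduction

Our sets encode strings in $\Omega=\mathbb Z_q^\ell$. An *array* is an $\ell\times u$ matrix over $\mathbb Z_q$. A string $z$ is *$\eta$-close* to an array $W$ if $z_i$ occurs in row $i$ of $W$ for all but $\eta\ell$ indices $i$. The next theorem says that $p$ passes cannot tell whether $p$ arrays account for all the live strings.

**Theorem 4.4 (Hidden Strings).** *There is an absolute constant $C_0$ such that the following holds. Let $p,s,\ell,u,t\ge1$ and $q\ge2$ be integers. Put $\delta=2^{-t}$ and $N=q^\ell$. Suppose that a real $\theta>0$ and an integer $b$ satisfy*
$$b\ge C_0p^4s\log^2N,\qquad \delta^2\ell\min\Big\{1,\frac{\ln(1+\theta)}p\Big\}\ge24\ln b,\qquad \ell\theta^2\le2u\ln b.\tag{1}$$
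*Let $\mathcal T$ be a random list of at most $b$ strings, each marginally uniform. Independently, let $\chi$ be a uniform bit and $W_1,\dots,W_p$ be independent uniform arrays.*

*Then there are $N^{9p+1}$ IDs, each labelled by a fixed string, and a random stream on these IDs with three properties.*

1. ***YES instance.*** *If $\chi=1$, every string of $\mathcal T$ labels a live ID.*
2. ***NO instance.*** *Given $\chi=0$, with probability at least $0.99$ the label of every live ID is $3\delta$-close to some $W_j$.*
3. *No $p$-pass $s$-bit algorithm guesses $\chi$ with probability above $0.6$.*

In each application, we fix an encoding of strings as sets. We show that a YES instance has unique coverage at least some value $v_1$. We also show that, with probability at least $0.98$, any $k$ live sets of a NO instance cover at most $v_0$ elements.

An algorithm with ratio above $v_0/v_1$, for either problem, then contradicts property 3. Indeed, the output IDs determine their sets, so we can test whether their coverage exceeds $v_0$. This test finds $\chi$ with probability at least $0.98\cdot\frac23>0.6$.

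### 4.2 Proof of Theorem 4.1

Choose $\delta=2^{-t}\in(\varepsilon/10,\varepsilon/5]$, and set
$$q=k,\qquad u=1,\qquad\theta=\frac{\delta^2}{48p},\qquad\ell=\lceil\theta^{-2}\ln b\rceil.\tag{2}$$
Since $\ln(1+\theta)\ge\theta/2$, the last two conditions of (1) hold. The first condition and $b\ge k$ hold for some $b=(kps/\varepsilon)^{O(1)}$. The number of IDs is then $(kps/\varepsilon)^{O(p^3\varepsilon^{-4}\log k)}$. This is at most $m$ if $s$ is below the claimed bound.

Encode $z$ as
$$E_z=\{(i,z_i):i\in[\ell]\}\subseteq[\ell]\times\mathbb Z_q.$$
Let $\mathcal T$ consist of the $q$ strings $z+(a,\dots,a)$, for $a\in\mathbb Z_q$ and one uniform $z$. Their sets partition the universe, so $v_1=k\ell$.

For a NO instance, let $Q$ contain the pairs $(i,a)$ such that $a$ occurs in row $i$ of some $W_j$. Then $\mathbb E|Q|=(1-(1-1/k)^p)k\ell$. The rows are independent, so by Hoeffding's inequality $|Q|$ exceeds its mean by $\delta k\ell$ with probability at most $e^{-2\delta^2\ell}<0.01$. By property 2, every live set has at most $3\delta\ell$ elements outside $Q$. We may therefore take
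$$v_0=\big(1-(1-1/k)^p+4\delta\big)k\ell.\qquad∎$$

Repeated sets are not essential here. We can make all sets distinct by writing their IDs on $\lceil\log m\rceil$ extra elements. Duplicating each original element $O(\varepsilon^{-1}\log m)$ times makes the extra elements negligible.

### 4.3 Proof of Theorem 4.2

Choose $\gamma\in(0,1/2)$ with binary entropy at most $\varepsilon/2$, and $\delta=2^{-t}$ with $(3\delta)^\gamma\le1/4$. Take $q=2$, and take $u,\theta,\ell$ as in (2). Condition (1) holds for some $b\ge k$ with $b=(ks)^{O_{p,\varepsilon}(1)}$. The number of IDs is also $(ks)^{O_{p,\varepsilon}(1)}$.

Let $h=\lfloor\log k\rfloor$. A random $h$-subset of $[\ell]$ meets a fixed set of size at most $3\delta\ell$ in at least $\gamma h$ points with probability at most $2^h(3\delta)^{\gamma h}\le2/k$. Put $J=k^2\ell$. By Hoeffding's inequality and a union bound, there are $h$-subsets $I_1,\dots,I_J$ such that, for every such fixed set, this happens for at most a $3/k$ fraction of them. Encode $z$ as
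$$\{(a,z|_{I_a}):a\in[J]\}\subseteq[J]\times\{0,1\}^h.$$

For a NO instance, let $Q$ contain the pairs $(a,w)$ such that $w$ is within Hamming distance $\gamma h$ of some $W_j|_{I_a}$. Then $|Q|\le pk^{\varepsilon/2}J$, and every live set has at most $3J/k$ elements outside $Q$. Thus $v_0=(pk^{\varepsilon/2}+3)J$.

A list of $2^h$ independent uniform strings has expected unique coverage $2^h(1-2^{-h})^{2^h-1}J\ge kJ/6$. Fix a list attaining this value, and obtain $\mathcal T$ by adding one uniform string to all its members. This preserves unique coverage, so $v_1=kJ/6$. For large $k$, we have $v_0/v_1<k^{-1+\varepsilon}$. ∎

### 4.4 Proof of Theorem 4.3

Fix $\delta=2^{-t}<\alpha/8$, and set
$$\theta=p,\qquad\ell=\Big\lceil\frac{24p\ln b}{\delta^2\ln(1+p)}\Big\rceil,\qquad u=\frac{18p^3}{\delta^2},\qquad q=\frac{pu}\delta.$$
The second condition of (1) holds by the choice of $\ell$. The third holds because $\ell\le36\delta^{-2}p\ln b$. Since $\ln q=O_\alpha(\ln(1+p))$, we have $q^\ell=b^{O_\alpha(p)}$. So the first condition and $b\ge q$ hold for some $b=(ps)^{O_\alpha(1)}$.

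For large $C$, we have $k\ge q$. Use the sets $E_z$ and the targets of Section 4.2, and repeat every update in $r=\lfloor k/q\rfloor$ disjoint universes. A YES instance has $rq\le k$ disjoint live sets of total size $rq\ell\ge k\ell/2$. In a NO instance, $k$ live sets cover at most $rpu\ell+3\delta k\ell\le4\delta k\ell$ elements. The quotient is at most $8\delta<\alpha$. There are $rq^\ell$ distinct sets and $rq^{\ell(9p+1)}$ IDs, as required. ∎

## 5 From Streams to Sketches

A *$p$-round sketch of width $d$* accesses $x\in\{0,1\}^m$ as follows. In each round it chooses a matrix $\Phi\in\{-1,0,1\}^{d\times m}$, using its earlier answers and its random bits, and receives $\Phi x$.

**Lemma 5.1 (Sketching Lemma).** *Let $m\ge2$ and $p,s\le m$. For each $x\in\{0,1\}^m$ there is a random stream $\sigma(x)$, of length $m^{O(1)}$ and with final vector $x$, such that the following holds. For every $p$-pass $s$-bit algorithm, there is a $p$-round sketch of width $O(ps+\log m)$ whose output on every $x$ is within distance $0.03$ of the algorithm's output on $\sigma(x)$.*

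We first show that a long sum of random vectors from dense sets masks all but a few linear measurements.

**Claim 5.2.** *Let $Z=Z_1+\dots+Z_T$, where the $Z_i$ are independent and uniform on sets $A_i\subseteq[m]^m$ of density at least $2^{-w}$. Put $\gamma=\sqrt{m\log(Tm)/T}$. There is $\Phi\in\{-1,0,1\}^{m\times m}$, with at most $w+3$ nonzero rows, such that $\|x-\Phi x\|_Z\le4m\gamma$ for all $x\in\{0,1\}^m$.*

*Proof.* We have $\mathsf H(Z)\le m\log(Tm)$. By Fact 2.1, some $i$ satisfies $\mathbb E_{a\in A_i}\Delta(Z-Z_i+a,Z)\le\gamma$. Let $A$ contain the $a\in A_i$ for which this distance is at most $2\gamma$. Then $|A|\ge|A_i|/2$, and for $a,a'\in A$,
$$\|a-a'\|_Z\le\|a-a'\|_{Z-Z_i}\le4\gamma.$$

Take a maximal $J\subseteq[m]$ such that the translates $A+\mathbf 1_F$, for $F\subseteq J$, are pairwise disjoint. These translates lie in $[m+1]^m$. Hence $2^{|J|}\le e\,2^{w+1}$, and $|J|\le w+3$.

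If $j\notin J$, two distinct subsets of $J\cup\{j\}$ give intersecting translates. Exactly one of them contains $j$, since otherwise we would obtain such a pair inside $J$. Thus $e_j-v_j\in A-A$ for some $\{-1,0,1\}$-vector $v_j$ supported on $J$. For $j\in J$, put $v_j=e_j$.

Let $\Phi$ have columns $v_j$. Then $x-\Phi x$ is a sum of at most $m$ members of $A-A$, which proves the claim. ∎

*Proof of Lemma 5.1.* Condition on the algorithm's random bits. Choose $R,T=m^{O(1)}$ and $w=O(ps+\log m)$ so that
$$\sqrt{ps/R},\qquad T2^{2ps-w},\qquad4m\sqrt{m\log(Tm)/T}\tag{3}$$
are each at most $1/(100p)$.

**The Stream.** The stream begins with $p$ *groups* of insertions, in the order $p,p-1,\dots,1$. Each group has $R$ *subgroups*, and each subgroup has $T$ *batches*. Batch $\beta$ inserts an independent uniform count vector $X_\beta\in[m]^m$. One last batch deletes $Y=\sum_\beta X_\beta-x$. Updates within a batch follow a fixed order.

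The *transcript* lists the memory states at all batch boundaries, in all passes. Let $\tau_j$ be its prefix up to the end of group $j$ in pass $j$, and let $\tau_{p+1}$ be the whole transcript. Then $\tau_1$ does not depend on $x$. Moreover, group $j$ is not read between the end of $\tau_j$ and the end of $\tau_{j+1}$.

**Conditioning on a Prefix.** Fix $x$ and $j$. The event $\tau_j=\tau$ has the form
$$X_\beta\in A_\beta(\tau)\text{ for all }\beta,\qquad Y\in A_{\rm del}(\tau),$$
where the sets do not depend on $x$. Write $A(\tau)=\prod_\beta A_\beta(\tau)$.

For fixed $X$, a prefix $\tau$ with $X\in A(\tau)$ is determined by the states that follow the deletion batch. There are at most $p$ such states, so $\sum_\tau\Pr[X\in A(\tau)]\le2^{ps}$.

Given $\tau_j=\tau$, the variable $X$ is uniform on a subset of $A(\tau)$. Its expected relative entropy with respect to the uniform distribution on $A(\tau)$ is
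$$\mathbb E_{\tau}\log\frac{\Pr[X\in A(\tau)]}{\Pr[\tau_j=\tau]}\le\log\sum_\tau\Pr[X\in A(\tau)]\le ps.$$

Choose a uniform subgroup $a$ of group $j$, and let $Z$ be the sum of its batches. Let $\nu_{\tau,a}$ be the law this sum would have if the batches were independent and uniform on their sets $A_\beta(\tau)$. Relative entropy with respect to a product measure is superadditive. By Pinsker's inequality, the conditional law of $Z$ is therefore within $\sqrt{ps/R}$ of $\nu_{\tau,a}$, on average over $\tau$ and $a$.

Each $A_\beta(\tau)$ is determined by at most $2p$ states, so it is one of at most $2^{2ps}$ sets. It also contains the uniform vector $X_\beta$. Hence, except with probability $T2^{2ps-w}$, all sets of subgroup $a$ have density at least $2^{-w}$.

**Extending the Prefix.** Let $X'$ denote the insertion batches outside subgroup $a$, and put
$$O=x-Z=\textstyle\sum X'-Y.$$
Given $\tau$, $a$ and $O=o$, the pair $(X',Y)$ is uniform over the pairs that lie in their prescribed sets and satisfy $\sum X'-Y=o$. Indeed, every such pair is completed by exactly the same choices for subgroup $a$, namely those in the prescribed sets with sum $x-o$.

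This conditional law does not depend on $x$, and $(\tau,X',Y)$ determines $\tau_{j+1}$. We can therefore sample $\tau_{j+1}$ from $(\tau_j,a,O)$ without knowing $x$.

**The Sketch.** Sample $\tau_1$. In round $j$, choose $a$ and apply Claim 5.2 to $\nu_{\tau_j,a}$. Query the nonzero rows of the resulting $\Phi$. Draw $Z'\sim\nu_{\tau_j,a}$, and sample $\tau_{j+1}$ with $\Phi x-Z'$ in place of $O$. Abort if a step is undefined.

Averaged over the true law of $\tau_j$, this step differs from the true step by at most the sum of the three terms in (3). The errors over the $p$ rounds total at most $0.03$, and $\tau_{p+1}$ determines the output. ∎

## 6 Layers of Decoys

From now on, the parameters are those of Theorem 4.4. We take $C_0$ large enough that $b\ge300p$.

### 6.1 Construction of the Layers

A *ball from an array $V$* is a random Hamming ball in $\Omega$. Its centre takes an independent uniform entry from each row of $V$. Its radius $\rho$ is independent of the centre, with $\Pr[\rho\ge r]=(1+\theta)^{-r}$ for all integers $r\ge0$.

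An *$M$-cloud from $V$* is a union of $M$ independent balls from $V$. An *$\eta$-perturbation* of an array resamples each row uniformly, independently with probability $\eta$.

Put
$$D=b^{6/\delta},\qquad M_j=D^{2(p+1-j)}.$$
To form *layer* $B_j\subseteq\Omega$, take $D$ independent $\delta$-perturbations of $W_j$, draw an $M_j$-cloud from each, and take the union.

**Lemma 6.1.** *With probability at least $0.99$, every string of every $B_j$ is $3\delta$-close to $W_j$.*

*Proof.* There are at most $2D^{2p+1}$ balls. By (1), each has radius above $\delta\ell$ with probability at most $(1+\theta)^{-\delta\ell}\le D^{-4p}$. There are $pD$ perturbations. Each resamples more than $2\delta\ell$ rows with probability at most $e^{-\delta\ell/3}\le b^{-8/\delta}$. The total failure probability is at most $2/D+pb^{-2/\delta}\le3/b$. ∎

### 6.2 Spanning Lemma

A *closure of rank $b$* is a monotone map $\mathrm{cl}:2^\Omega\to2^\Omega$ with two properties. First, $B\subseteq\mathrm{cl}(B)$ for all $B$. Second, no sequence $z_1,\dots,z_{b+1}$ satisfies $z_i\notin\mathrm{cl}(\{z_1,\dots,z_{i-1}\})$ for all $i$. We do not require idempotence, and we write $\mathrm{cl}^r$ for the $r$th iterate.

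**Lemma 6.2 (Spanning Lemma).** *For every fixed closure of rank $b$ and every $j\in[p]$, with probability at least $1-4/b$,*
$$B_{j+1}\cup\dots\cup B_p\cup\mathcal T\subseteq\mathrm{cl}^{t+2}(B_j).$$

Fix $j$, and write $M=M_j$, $W=W_j$ and $B=B_j$. A *fresh cloud* is an $M$-cloud from a uniform array, independent of everything else. We show that the layer spans a few fresh clouds, and that these in turn span all the later layers. The first claim is a sampling lemma in the style of Gärtner and Welzl [6].

**Claim 6.3.** *If $Y_0,\dots,Y_h$ are exchangeable random subsets of $\Omega$, then*
$$\Pr[Y_0\not\subseteq\mathrm{cl}(Y_1\cup\dots\cup Y_h)]\le b/(h+1).$$

*Proof.* Call $i$ bad if $Y_i$ has a point outside the closure of the union of the other sets. If $b+1$ indices were bad, their points would form a forbidden sequence, by monotonicity. So at most $b$ indices are bad, and all indices are equally likely to be bad. ∎

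**Claim 6.4.** *A fresh cloud lies in $\mathrm{cl}^{t+1}(B)$ with probability at least $1-4b^{-5}$.*

*Proof.* For $0\le r\le t$, draw an $M$-cloud from a $2^{-r}$-perturbation of $W$, independently of $B$ given $W$. Let $f_r$ be the probability that this cloud is not contained in $\mathrm{cl}^{t+1-r}(B)$. For $r=0$, the cloud is fresh. For $r=t$, it is exchangeable with the $D$ clouds of the layer, so $f_t\le b/D$.

Let $r<t$, and let $V_0$ be a $2^{-r}$-perturbation of $W$. Form $V_1,\dots,V_h$ by taking each row from $V_0$ or from $W$, according to independent fair coins. Each of these arrays is a $2^{-r-1}$-perturbation of $W$.

The arrays $V_0,\dots,V_h$ are exchangeable. To see this, note that row $i$ of $W$ and row $i$ of $V_0$ have a symmetric joint law, independently over $i$. Condition on these pairs of rows as unordered pairs. Then all $h+1$ arrays, including $V_0$, choose each row independently and uniformly from the corresponding pair.

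Draw an $M$-cloud from each array. By Claim 6.3, the cloud from $V_0$ lies in the closure of the other clouds, except with probability $b/(h+1)$. Those clouds all lie in $\mathrm{cl}^{t-r}(B)$, except with probability $hf_{r+1}$. Hence
$$f_r\le\inf_{h\ge0}\Big(\frac b{h+1}+hf_{r+1}\Big)\le2\sqrt{bf_{r+1}}.$$
Equivalently, $f_r/(4b)\le\sqrt{f_{r+1}/(4b)}$. Applying this $t$ times gives $f_0\le4bD^{-\delta}=4b^{-5}$. ∎

The next claim is the reason for using geometrically distributed radii.

**Claim 6.5.** *Let $A\subseteq\Omega$, and let $\mu(A)$ be the probability that a ball from a uniform array meets $A$. If $\mu(A)\ge1/M$, then a fresh cloud meets $A$ with probability at least $1/(b+1)$.*

*Proof.* A ball from $V$ meets $A$ with probability
$$\psi(V)=\mathbb E_z\,(1+\theta)^{-\operatorname{dist}(z,A)},$$
where $z$ is its centre.

Fix all rows except row $i$, and let $g(a)$ be this expectation with $z_i$ set to $a$. Any two values of $g$ are within a factor $1+\theta$, and $\psi(V)$ is an average of $u$ such values. Changing one entry of row $i$ therefore increases $\psi$ by at most $(\theta/u)\min g\le(\theta/u)\psi(V)$.

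Thus $\ln\psi$ has bounded differences $\theta/u$ in its $\ell u$ independent arguments. Write $\mu=\mu(A)=\mathbb E\psi$. The exponential moment bound in McDiarmid's inequality [15], Jensen's inequality and (1) give
$$\mathbb E\psi^2\le\exp\Big(2\,\mathbb E\ln\psi+\frac{\ell\theta^2}{2u}\Big)\le b\mu^2.$$

Let $\xi$ count the balls of a fresh cloud that meet $A$. Then $\mathbb E\xi=M\mu\ge1$ and $\mathbb E\xi^2\le M\mu+b(M\mu)^2$. It follows that $\Pr[\xi>0]\ge(\mathbb E\xi)^2/\mathbb E\xi^2\ge1/(b+1)$. ∎

*Proof of Lemma 6.2.* Draw $h=b^3$ fresh clouds, and let $A$ be the complement of the closure of their union. By Claim 6.4, they all lie in $\mathrm{cl}^{t+1}(B)$, except with probability $4/b^2\le1/b$. In that case, $\Omega\setminus A\subseteq\mathrm{cl}^{t+2}(B)$.

By Claim 6.3, one more fresh cloud meets $A$ with probability at most $b/(h+1)$. Claim 6.5 therefore gives
$$\Pr[\mu(A)\ge1/M]\le\frac{b(b+1)}{h+1}\le\frac2b.$$

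The later layers and the targets are independent of $A$. Together they consist of at most $b+\sum_{i>j}DM_i\le2M/D$ balls and single strings. Each ball is marginally a ball from a uniform array, and each target is uniform. So each of them meets $A$ with probability at most $\mu(A)$. If $\mu(A)<1/M$, they all avoid $A$, except with probability $2/D\le1/b$. Adding the three failure probabilities proves the lemma. ∎

## 7 Proof of Theorem 4.4

### 7.1 Construction of the Instance

Put $K=N^9$ and $I_j=[K]^{p+1-j}$. Thus $I_{p+1}$ is a singleton, and $I_j$ consists of $K$ *blocks*, each a copy of $I_{j+1}$. The IDs are $\Omega\times I_1$, labelled by their first coordinate, so $m=N^{9p+1}$.

For a *pattern* $\pi\in\{0,1\}^{I_j}$, the vector $e_z\otimes\pi$ selects the copies of $z$ specified by $\pi$. Working down from $j=p+1$, we define a random list $\mathcal P_j$ of patterns and a random vector $x_j\in\{0,1\}^{\Omega\times I_j}$.

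The list $\mathcal P_{p+1}$ contains only the pattern $1$. The vector $x_{p+1}$ is $\chi$ times the indicator of the set of targets.

For $j\le p$, make the following independent choices.

- Choose a uniform *special block* $c_j\in[K]$.
- For each $c\in[K]$, choose a uniform $z_c\in\Omega\cup\{\bot\}$.
- For each $c\in[K]$, choose a uniform member $\pi_c$ of a new independent copy of $\mathcal P_{j+1}$.

Put $y_c=e_{z_c}\otimes\pi_c$ if $z_c\in B_j$, and $y_c=0$ otherwise. The vector $x_j$ holds $x_{j+1}$ in block $c_j$, and holds $y_c$ in every other block $c$.

The list $\mathcal P_j$ contains the members of $\mathcal P_{j+1}$, placed in block $c_j$. It also contains one new pattern for each $z\in\Omega$. This pattern holds $\pi_c$ in every block $c\ne c_j$ with $z_c=z$, and is zero elsewhere.

Two properties follow by induction.

- **(P1)** The list $\mathcal P_j$ has fixed length at most $bN$. It is independent of the layers, the targets and $\chi$.
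- **(P2)** The vector $x_j$ is a sum of at most $bN$ terms $e_z\otimes\pi$, with $\pi\in\mathcal P_j$ and $z\in B_j\cup\dots\cup B_p\cup\mathcal T$.

The hard stream is $\sigma(x_1)$ from Lemma 5.1. If $\chi=1$, all targets are live. If $\chi=0$, all live labels lie in the layers. Together with Lemma 6.1, this proves properties 1 and 2 of the theorem.

For property 3, Lemma 5.1 shows that it suffices to bound by $0.55$ the success probability of any $p$-round sketch of width $d=O(ps+\log m)$. By averaging, we may assume that the sketch is deterministic.

The second condition of (1) gives $N\ge b^{16\cdot4^t}$, and in particular $p,s,b\le m$. Since $\log m=O(p\log N)$, the first condition gives, for large $C_0$,
$$(2(b+1)m+1)^{pd}\le2^b.\tag{4}$$

### 7.2 Hiding the Inner Instance

Let $\Xi_j$ denote all random choices at levels $j,\dots,p+1$, including their layers, the targets and $\chi$. Let $x_j^0$ be $x_j$ with its special block set to zero. The pair $(c_j,x_j^0)$ is independent of $\Xi_{j+1}$.

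**Lemma 7.1 (Hiding Lemma).** *Let $\varphi$ be a fixed $\{-1,0,1\}$-matrix with at most $pd$ rows and with columns indexed by $\Omega\times I_j$. Then*
$$\Delta\big((c_j,\varphi x_j,\Xi_{j+1}),\ (c_j,\varphi x_j^0,\Xi_{j+1})\big)\le5/b.$$

*Proof.* Let $\varphi_c$ be the restriction of $\varphi$ to block $c$. Given $B_j$, the vectors $y_c$ are independent. Put
$$Z=\sum_c\varphi_cy_c,\qquad Z_{-c}=Z-\varphi_cy_c,$$
and let $\|\cdot\|_c$ denote $\|\cdot\|_{Z_{-c}}$, computed conditionally on $B_j$. Conditioning on $B_j$, $c_j$ and $\Xi_{j+1}$ bounds the distance in the lemma by
$$\mathbb E\,\|\varphi_{c_j}x_{j+1}\|_{c_j}.\tag{5}$$

**Strings of the Layer Are Masked.** Fix $B_j$. By (4), we have $\mathsf H(Z)\le b$. Put $\kappa=\sqrt{b/K}$. Let $c$ be uniform, and let $y$ be an independent copy of $y_c$. Fact 2.1 gives
$$\mathbb E_{c,y}\,\Delta(Z_{-c}+\varphi_cy,Z)\le\kappa.$$
Since $\Pr[y=0]\ge1/(N+1)$, it follows that $\mathbb E_c\Delta(Z_{-c},Z)\le(N+1)\kappa$. By the triangle inequality, $\mathbb E_{c,y}\|\varphi_cy\|_c\le(N+2)\kappa$.

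Define
$$\Gamma=\sum_{z\in B_j}\ \sum_{\pi\in\mathcal P_{j+1}}\|\varphi_{c_j}(e_z\otimes\pi)\|_{c_j}.$$
The definition of $y$ and (P1) imply
$$\mathbb E\Gamma\le(N+1)\cdot bN\cdot(N+2)\kappa\le4bN^3\kappa.\tag{6}$$

**The Inner Instance Is a Short Combination.** Fix $c_j$ and $\mathcal P_{j+1}$. Call the vectors $\varphi_{c_j}(e_z\otimes\pi)$, for $\pi\in\mathcal P_{j+1}$, the *generators* of $z$. Let $\mathrm{cl}(B)$ contain $z$ if every generator of $z$ is a signed sum of at most $b$ generators of strings in $B$. The empty sum is allowed.

This map is monotone and satisfies $B\subseteq\mathrm{cl}(B)$. To check its rank, take any sequence of $b+1$ strings and choose one generator of each. The $2^{b+1}$ subset sums have entries of absolute value at most $(b+1)m$. By (4), two of them coincide. The last generator in their symmetric difference is then a signed sum of at most $b$ earlier ones. So no forbidden sequence exists, and $\mathrm{cl}$ is a closure of rank $b$.

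By (P1), this closure is independent of the layers and targets, so Lemma 6.2 applies. Together with (P2), it shows that with probability at least $1-4/b$, the vector $\varphi_{c_j}x_{j+1}$ is a signed sum of at most $bN\cdot b^{t+2}$ generators of strings in $B_j$. In that case,
$$\|\varphi_{c_j}x_{j+1}\|_{c_j}\le Nb^{t+3}\Gamma.$$

The left side is always at most one. Using (6), $K=N^9$ and $N\ge b^{16\cdot4^t}$, we bound (5) by
$$\frac4b+4b^{t+4}N^4\sqrt{\frac b{N^9}}\le\frac5b.\qquad∎$$

### 7.3 Round Elimination

Let $O_{\le j}$ be the answers in the first $j$ rounds, and let $\mathbf c_j=(c_1,\dots,c_j)$.

**Claim 7.2.** *For $0\le j\le p$, the law of $(O_{\le j},\mathbf c_j,\Xi_{j+1})$ is within $5j/b$ of a law under which $\Xi_{j+1}$ has its true distribution and is independent of $(O_{\le j},\mathbf c_j)$.*

*Proof.* The case $j=0$ is trivial. For $j\ge1$, fix values $o$ of $O_{\le j-1}$ and $\mathbf c$ of $\mathbf c_{j-1}$. The answers $o$ determine the matrices of the first $j$ rounds. Stack all of them into one matrix $\Phi$, which has at most $pd$ rows. Let $\varphi$ be its restriction to the nested block $\mathbf c$.

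Write $x_1=y+x_j$, where $x_j$ is placed in block $\mathbf c$ and $y$ holds the decoys of the earlier levels. Given $\mathbf c$, the vector $y$ is independent of $\Xi_j$. The event $O_{\le j-1}=o$ prescribes the first $j-1$ parts of $\Phi y+\varphi x_j$, and the next answer is its last part.

Consequently, the law of the next answer given $(o,\mathbf c,\Xi_j)$ depends on $\Xi_j$ only through $\varphi x_j$. We may generate this answer by a randomized rule applied to $(o,\mathbf c,\varphi x_j)$, defined arbitrarily on inputs of probability zero.

By induction, at a cost of $5(j-1)/b$ we may make $\Xi_j$ independent of $(o,\mathbf c)$, and hence of $\varphi$. By Lemma 7.1, at a further cost of $5/b$ we may replace $\varphi x_j$ by $\varphi x_j^0$. After these replacements, $(o,\mathbf c,c_j,\varphi x_j^0)$ is independent of $\Xi_{j+1}$. Applying the rule preserves this independence and does not increase the distance. ∎

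Take $j=p$. The uniform bit $\chi$ is part of $\Xi_{p+1}$, so the sketch guesses it with probability at most $1/2+5p/b\le0.55$. The streaming algorithm therefore succeeds with probability at most $0.58$. This completes the proof of Theorem 4.4. ∎

## 8 Conclusions

With deletions and subpolynomial space, $p\le k$ passes for Max Coverage are worth exactly $p$ greedy steps. For Max Unique Coverage, the best subcollection of the greedy sets is optimal up to a constant factor.

Two questions remain. First, for polylogarithmic space and suitably large polylogarithmic $k$, our pass bound is tight in the number of distinct sets. In terms of the number of IDs, it leaves a gap between $\sqrt{\log m/\log\log m}$ and $\log m/\log\log m$. Second, our streams let counts exceed one before the deletions arrive, as does the reduction [1] used in [3]. Restricting intermediate counts can make algorithms stronger than sketches [11], and we do not know whether greedy stays optimal when all counts remain in $\{0,1\}$ throughout.
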